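\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Half}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\Err}{\mathcal E}
\newcommand{\eps}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The $d$-variation of $SLE$ curves and natural parametrization}
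\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\kappa<8$, we prove that the $d$-variation of $SLE_\kappa$ along
deterministic partitions of capacity time converges to a constant multiple of
the natural parametrization, as conjectured by Lawler and Sheffield. The
convergence holds in $L^1$ with a power rate, and almost surely under a
logarithmic condition on the mesh. Lawler's derivative sums also converge, with
an explicit constant. The same results hold for $\kappa>8$. For $\kappa=8$ the
sums over the grid $k/n$ tend to zero, and the area is recovered after
multiplying by $\sqrt{\log n}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Let $B$ be a planar Brownian motion and let $0=t_0<\dots<t_k=1$ be a fixed
partition. When the mesh is small, $\sum_{t_j\le t}|B_{t_j}-B_{t_{j-1}}|^2$ is
close to $2t$. Thus the natural clock of the path is recovered by adding up the
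$d$th powers of its increments, where $d=2$ is its dimension. Dudley
\cite{Dudley} showed that the convergence is almost sure if the $n$th partition
has mesh $o(1/\log n)$.

Schramm's $SLE_\kappa$ curve $\gamma$ \cite{Schramm} comes with a different
clock, the half-plane capacity. For $\kappa<8$ the curve has dimension
$d=1+\kappa/8$ \cite{RS,Beffara}. Lawler \cite{Ldim} and Lawler and Sheffield
\cite{LS} listed several limits that ought to give its $d$-dimensional length,
and conjectured that they exist and agree up to constants. Apart from two
versions of Minkowski content, the list consists of the \emph{$d$-variation} and
the \emph{derivative sums}
\begin{equation}\label{sums}
 \sum_{k\le nt}\Big|\gamma\Big(\frac kn\Big)-\gamma\Big(\frac{k-1}n\Big)\Big|^d,
 \qquad
 \sum_{k\le nt}n^{-d/2}\int_\Half\big|f_{(k-1)/n}'(z/\sqrt n)\big|^d\,\nu(dz).
\end{equation}
Here $f_t$ is the centered inverse Loewner map, and the basic choice of $\nu$ is
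the unit mass at $i$. They expected the first limit to be independent of the
partitions used, and the second to depend on $\nu$ only through a constant
\cite[Sections 2.2.3 and 2.2.4]{LS}. A variant of the first sum was studied
numerically by Kennedy \cite{Kennedy}.

The natural parametrization $\Theta_t$ was constructed in \cite{LS} for
$\kappa<4(7-\sqrt{33})$, and by Lawler and Zhou \cite{LZ} for all $\kappa<8$.
The main theorem of \cite{LZ} gives $L^1$ convergence of the second sum along
dyadic $n$ for one special $\nu$, the one that makes the summands conditional
expectations of the increments of $\Theta$. Lawler and Rezaei later proved that
$\Theta$ is H\"older continuous \cite{LRbasic} and that it is a multiple of the
Minkowski content \cite{LR}. Holden and Yuan \cite{HY} identified it with a
$\psi$-variation, in which one takes a supremum over all partitions and corrects
$x^d$ by an iterated logarithm. An exact Hausdorff gauge was found in
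\cite{OAI}, and Zhan \cite{ZhanH} identified the resulting measure with
$\Theta$. For the sums (\ref{sums}), the closest results are Lawler's moment
bounds and subsequential limits for truncated derivative sums \cite{Ldim}, and
the finiteness of the $p$-variation for $p>d$ \cite{Werness,FT}. To our
knowledge, convergence of the $d$-variation, or of the derivative sum at $i$,
was not known for any $\kappa$.

We prove that both sums converge for all $\kappa\ne8$ along arbitrary
deterministic partitions, and we find the correct normalization at $\kappa=8$.
The idea is to weight the path by $|f_t'|^d$. Under this weighting the reverse
Loewner flow is driven by a recurrent one-dimensional diffusion, so the shape of
$f_t$ near the tip forgets the distant past. As a result, all local quantities
of homogeneity $d$ have nearly proportional conditional expectations.

\subsection{Notation}

Let $\kappa>0$, $a=2/\kappa$, and
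\[
 d=\min\{1+\kappa/8,\,2\},\qquad \alpha=1-d/2,\qquad r=\min\{1,4a\},\qquad
 q=|2a-\tfrac12|.
\]
Then $d=1+r/(4a)$ and $0\le\alpha<1/2$. If $\kappa\neq8$ then $\alpha<q$, while
$q=0$ if $\kappa=8$. The letters $C,c,u$ denote positive constants that may
change from line to line. They may depend on $\kappa$ and on the measure $\nu$
under discussion.

Let $U$ be a standard Brownian motion with filtration $\F_t$, and let
\[
 \partial_tg_t(z)=\frac a{g_t(z)-U_t},\qquad g_0(z)=z,\qquad
 f_t(z)=g_t^{-1}(z+U_t).
\]
The curve $\gamma(t)=f_t(0)$ exists and is continuous \cite{RS,LSW}. For
$\kappa\ge8$, the hull at time $t$ is $\gamma[0,t]$, and each bounded subset of
$\Half$ is covered in finite time. We have
$\diam\gamma[0,t]\le C(\sqrt t+\max_{s\le t}|U_s|)$ \cite[Lemma 4.13]{Lbook}. We
write $f^\omega_s$ for the map obtained from another driving function $\omega$.
Thus $f_{t+s}=f_t\circ f_s^\omega$ when $\omega=U_{t+\cdot}-U_t$.

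For $z=x+iy=|z|e^{i\theta}\in\Half$, put
\[
 G(z)=y^{d-2}(\sin\theta)^{4a-r},\qquad H(z)=\frac{y^{2-d}}{(\sin\theta)^{r}},
 \qquad H^+(z)=\frac{(1+|z|)^{2-d}}{(\sin\theta)^{r}}.
\]
Note that $H(i)=1$ and $GH=(\sin\theta)^{2q-1}$. For $\kappa<8$, $G$ is the
Green's function, and for $\kappa\ge8$ it equals one. Let $T_w$ be the time at
which $w$ is swallowed. The process
\[
 M_t(w)=|g_t'(w)|^{2-d}\,G(g_t(w)-U_t),\qquad t<T_w,
\]
is a local martingale. We set $M_t(w)=0$ for $t\ge T_w$ and define $\phi$ by
$\E M_1(w)=G(w)(1-\phi(w))$.

Let $\rho$ be the hyperbolic distance in $\Half$, so that
$\cosh\rho(z,i)=(1+|z|^2)/(2y)$. Both $\log y$ and $\log H$ are Lipschitz for
$\rho$. We use the distortion theorem in the following form: if $F$ is univalent
on $\Half$, then
\begin{equation}\label{koebe}
 |F'(z')|\le e^{C\rho(z,z')}|F'(z)|,\qquad
 |F(z')-F(z)|\le e^{C\rho(z,z')}\,\Im(z)\,|F'(z)|.
\end{equation}

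\subsection{Review of natural parametrization}

\begin{theo}[\cite{LZ}]\label{thA}
Let $\kappa<8$ and let $\Omega$ be a domain with compact closure in $\Half$.
There is a continuous increasing adapted process $\Theta_t(\Omega)$, starting at
$0$, such that $\Theta_t(\Omega)+\int_\Omega M_t\,dA$ is a martingale. It is the
$L^1$ limit as $n\to\infty$ of
\[
 \sum_{j\le t2^n}\int_\Half|f_{(j-1)2^{-n}}'(z)|^d\,\phi(2^{n/2}z)\,G(z)\,
 1\{f_{(j-1)2^{-n}}(z)\in\Omega\}\,dA(z).
\]
\end{theo}

The natural parametrization $\Theta_t$ is the limit of $\Theta_t(\Omega)$ as
$\Omega\uparrow\Half$. For $\kappa\ge8$ we let $\Theta_t=\Area\gamma[0,t]$. Let
$\mu_t$ be the image under $\gamma$ of the measure $d\Theta$ on $[0,t]$. We need
only the following properties, which are elementary for $\kappa\ge8$.

\begin{theo}[\cite{LS,LRbasic,LR,RZ}]\label{thB}
The process $\Theta$ is continuous and increasing, and it is multiplied by $b^d$
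when the curve is dilated by $b$. Moreover:
\begin{itemize}
\item $\mu_1$ is carried by $\Half$, and its mean is $\phi G\,dA$.
\item For fixed $t$ and $h$, $\Theta_{t+h}-\Theta_t=\int|f_t'|^d\,d\tilde\mu_h$,
where $\tilde\mu$ is associated with the driving function $U_{t+\cdot}-U_t$.
\item $\E[\mu_\infty(\{|z|\le1\})^2]<\infty$.
\end{itemize}
\end{theo}

The last item is from \cite{RZ}; see \cite{ZhanE} for sharp tail bounds.

\subsection{Local increments}

For an interval $I=[t,t+h]$, $z\in\Half$ and a measure $\nu$ on $\Half$, let
\[
 V_I=|\gamma(t+h)-\gamma(t)|^d,\qquad \Theta_I=\Theta_{t+h}-\Theta_t,\qquad
 D_I(z)=h^{d/2}|f_t'(\sqrt h\,z)|^d,
\]
and let $D_I=D_I(i)$ and $D^\nu_I=\int D_I(z)\,\nu(dz)$. We say that $\nu$ is
\emph{tame} if $\int H^+(z)e^{\eps\rho(z,i)}\nu(dz)<\infty$ for some $\eps>0$.
Finite measures with compact support in $\Half$ are tame. For $\kappa\ne8$, so
is $\phi G\,dA$ (Lemma \ref{flux}). For $\kappa\ne8$ set
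\[
 c_0=a\int_0^\pi(\sin\theta)^{2q-1}\,d\theta
    =\frac{a\sqrt\pi\,\Gamma(q)}{\Gamma(q+1/2)}.
\]
The next lemma is the main estimate of the paper.

\begin{lemma}\label{main}
Let $\kappa\ne8$, and let $\Phi$ be $V$, $\Theta$, or $D^\nu$ with $\nu$ tame.
There are constants $c(\Phi),C,u$ such that the following hold for every
$I=[t,t+h]$.
\begin{itemize}
\item[(a)] $\E\Phi_I\le Ch(t+h)^{-\alpha}$. Also
$\E D_I(z)\le CH^+(z)\,h(t+h)^{-\alpha}$ for all $z$.
\item[(b)] If $h\le s\le t$, then
\[
 \E\,\big|\E[\Phi_I-c(\Phi)D_I\mid\F_{t-s}]\big|\le Ch\,t^{-\alpha}(h/s)^u.
\]
\item[(c)] If $h\le\Lambda\le s\le2\Lambda$ and $s\le t$, then
\[
 \E\big(\Phi_I-(h/\Lambda)^uD_{[t-s,\,t-s+\Lambda]}\big)^+
 \le Ch\,t^{-\alpha}(h/\Lambda)^u.
\]
\end{itemize}
Moreover, $c(V)>0$, $c(\Theta)=c_0$ and $c(D^\nu)=\int H\,d\nu$.
\end{lemma}

\subsection{The main theorems}

A \emph{partition} $\pi$ is a deterministic finite partition of $[0,1]$ into
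intervals, and $|\pi|$ is its mesh. By scaling, $[0,1]$ can be replaced by any
$[0,T]$. We write
\[
 \Phi_\pi(t)=\sum_{I\in\pi,\ I\subset[0,t]}\Phi_I .
\]

\begin{theorem}\label{th1}
Let $\kappa\ne8$. There are constants $c_\kappa,C,u,K\in(0,\infty)$ such that,
for every partition $\pi$,
\[
 \E\Big[\sup_{t\le1}|V_\pi(t)-c_\kappa\Theta_t|\Big]\le C|\pi|^u .
\]
If $|\pi_n|\le(\log n)^{-K}$ for all large $n$, then with probability one
$V_{\pi_n}(t)\to c_\kappa\Theta_t$ uniformly on $[0,1]$. In particular, the first
sum in \textup{(\ref{sums})} converges almost surely as $n\to\infty$ through all
integers.
\end{theorem}

\begin{theorem}\label{th2}
Let $\kappa\neq8$ and $\int H^+d\nu<\infty$. Then, as $|\pi|\to0$,
\[
 \E\Big[\sup_{t\le1}\Big|D^\nu_\pi(t)-\frac{\int H\,d\nu}{c_0}\,\Theta_t\Big|\Big]
 \longrightarrow0 .
\]
If $\nu$ is tame, the left side is at most $C|\pi|^u$. If $\nu$ has compact
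support, the convergence is almost sure under a mesh condition as in Theorem
\ref{th1}.
\end{theorem}

The constant $c_0$ diverges as $\kappa\to8$, and at $\kappa=8$ the statement
changes.

\begin{theorem}\label{th3}
Let $\kappa=8$, let $\pi_n$ be the partition into intervals of length $1/n$, and
let $\nu$ be finite with compact support. There is $c_8\in(0,\infty)$ such that
\[
 \sqrt{\log n}\;V_{\pi_n}(t)\to c_8\Area\gamma[0,t],\qquad
 \sqrt{\log n}\;D^\nu_{\pi_n}(t)\to\frac{2\int H\,d\nu}{\sqrt\pi}\Area\gamma[0,t].
\]
In both cases the supremum over $t\le1$ of the difference tends to zero in $L^1$.
\end{theorem}

\begin{remarks}
(1) For $\nu=\phi G\,dA$ and dyadic $\pi$, $D_\pi^\nu$ is the sum in Theorem
\ref{thA} with $\Omega=\Half$, and $\int H\,d\nu=c_0$. Theorem \ref{th2} gives it
a power rate, and hence almost sure convergence.

(2) Almost sure convergence needs some condition on the mesh. It follows from
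\cite{HY} that the supremum of $V_\pi(1)$ over $|\pi|<1/j$ is almost surely
infinite. So finitely many partitions of mesh less than $1/j$ make the maximum
exceed $j$ with probability at least $1-2^{-j}$. Listing these for
$j=1,2,\dots$ gives a sequence with $|\pi_n|\to0$ and
$\limsup V_{\pi_n}(1)=\infty$.

(3) If $\int H\,d\nu=\infty$, restricting $\nu$ to compact sets shows that
$D_\pi^\nu(1)\to\infty$ in probability. The hypothesis of Theorem \ref{th2} is
therefore optimal for $\kappa>8$, where $H^+=H$. We do not claim this for
$\kappa<8$. We do not determine the best $u$ and $K$, and for $\kappa=8$ we treat
neither general partitions nor almost sure convergence.
\end{remarks}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2} given Lemma \ref{main}]
Let $\Phi$ be $V$, or $D^\nu$ with $\nu$ tame. Put $c=c(\Phi)/c_0$ and
$\Delta_I=\Phi_I-c\,\Theta_I$. Fix $u<1/2$ for which the lemma holds for both
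$\Phi$ and $\Theta$, and let $u_1=u^2/4$. Since $D_{[0,t]}=t^{d/2}$, part (c)
with $s=\Lambda=t$ gives
\begin{equation}\label{trunc}
 \E(\Phi_I-h^u)^++\E(\Theta_I-h^u)^+\le Ch^{1+u}t^{-\alpha-u},
 \qquad I=[t,t+h],\quad h\le t\le1 .
\end{equation}
Note that $\alpha+u<1$. For a family $\pi$ of nonoverlapping intervals, let
$S(\pi)$ be the largest absolute value of a partial sum of the $\Delta_I$,
$I\in\pi$, taken from left to right.

\smallskip\emph{Step 1: one scale.}
Let $h=2^{-k}$. Let $\I$ be a finite family of subintervals of $[0,1]$ with
lengths in $[h/4,h]$, at most $N$ of which begin in any interval of length $h$.
We claim that there is a random variable $\Err\ge0$ with $\E\Err\le CNh^{u_1}$
such that, for each nonoverlapping $\pi\subset\I$ and each $x\ge0$,
\begin{equation}\label{onescale}
 \Prob\{S(\pi)>\Err+Ch^{u_1}x\}\le Ch^{-1}e^{-x}.
\end{equation}

Let $p=\lceil h^{-u/4}\rceil$ and $s=ph$. Suppose $I\in\I$ begins at $t\ge s$.
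Let $\F_I=\F_{t-s}$, let $\bar\Delta_I$ be $\Delta_I$ truncated to $[-b,b]$ with
$b=(1+c)h^u$, and let $\xi_I=\bar\Delta_I-\E[\bar\Delta_I\mid\F_I]$. By
(\ref{trunc}), and by (b) for $\Phi$ and $\Theta$,
\[
 \E|\Delta_I-\xi_I|\le2\E|\Delta_I-\bar\Delta_I|+\E\big|\E[\Delta_I\mid\F_I]\big|
 \le Ch^{1+u_1}t^{-\alpha-u}.
\]
Define
\[
 \Err=\sum_{I\in\I,\ t<s}|\Delta_I|+\sum_{I\in\I,\ t\ge s}
 \Big(|\Delta_I-\xi_I|+h^{u/2}\,\E\big[|\Delta_I|\bigm|\F_I\big]\Big).
\]
By (a), the first sum has mean at most $CNs^{1-\alpha}$, and
$\E\Err\le CNh^{u_1}$.

Number the intervals of $\pi$ that begin at or after $s$ from left to right, and
split them into residue classes modulo $4p+4$. Consecutive members of a class
begin at least $s+h$ apart, so within a class the $\xi_I$ are martingale
differences. Let $v=h^{-u/2}/(2+2c)$. Then $|v\xi_I|\le1$, and
$e^y\le1+y+y^2$ for $|y|\le1$, so
\[
 \E[e^{\pm v\xi_I}\mid\F_I]\le\exp\big(v^2b\,\E\big[|\Delta_I|\bigm|\F_I\big]\big).
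\]
Apply the maximal inequality to the two resulting supermartingales, and note
that $vb\le h^{u/2}$. Off an event of probability $2e^{-x}$, every partial sum of
the $\xi_I$ in the class has absolute value at most
$x/v+h^{u/2}\sum\E[|\Delta_I|\mid\F_I]$, the sum being over the class. Adding up
the classes proves (\ref{onescale}).

\smallskip\emph{Step 2: convergence in $L^1$.}
Given a partition $\pi$, let $\pi^k$ consist of its intervals with length in
$(2^{-k-1},2^{-k}]$. Step 1 with $\I=\pi^k$ gives
$\E S(\pi^k)\le C(k+1)2^{-ku_1}$. We have
\begin{equation}\label{decomp}
 \sup_{t\le1}|\Phi_\pi(t)-c\,\Theta_t|\le\sum_{k:\ 2^{-k-1}<|\pi|}S(\pi^k)
 +c\max_{I\in\pi}\Theta_I .
\end{equation}
The last term has mean at most $C|\pi|^u$. This follows from (\ref{trunc}) for
intervals $[t,t+h]$ with $t\ge h$, and from $\Theta_I\le\Theta_{2|\pi|}$ for the
others. We obtain the power rates, with $c_\kappa=c(V)/c_0$. If we only know that
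$\int H^+d\nu<\infty$, we split $\nu$ into a compactly supported part and a
remainder $\nu'$, and use the bound $\E D^{\nu'}_\pi(1)\le C\int H^+d\nu'$ from
(a).

\smallskip\emph{Step 3: a maximal estimate.}
Let $Q$ range over the dyadic intervals of length $h=2^{-k}$ in $[0,1]$. Let
$V^*_{Q,j}$, $\Theta^*_{Q,j}$ and $O_{Q,j}$ be the maxima of $V_I$, $\Theta_I$
and $\diam\gamma(I)$ over dyadic $I\subset Q$ of length $2^{-j}h$. If
$Q\ne[0,h]$, let $Q^-$ be the preceding interval. Then
\[
 V^*_{Q,j}\le2^{-ju}D_{Q^-}+\sum_I(V_I-2^{-ju}D_{Q^-})^+,
\]
and the same holds for $\Theta$. By (a), and by (c) with $\Lambda=h$,
\[
 \E\sum_{Q\ne[0,h]}(V^*_{Q,j}+\Theta^*_{Q,j})\le C2^{-ju},\qquad j\ge0 .
\]
Continuity and dyadic expansion give
$O_{Q,j}\le2\sum_{j'\ge j}(V^*_{Q,j'})^{1/d}$. We apply Minkowski's inequality,
and for $Q=[0,h]$ we use
$\E[(\diam\gamma[0,h])^d+\Theta_h]\le Ch^{d/2}$. The result is
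\begin{equation}\label{maximal}
 \E\sum_Q\big(O_{Q,j}^d+\Theta^*_{Q,j}\big)\le C2^{-ju},\qquad0\le j\le k .
\end{equation}

\smallskip\emph{Step 4: almost sure convergence.}
Let $j=\lfloor ku_1/4\rfloor$, with $k$ so large that $j\ge3$. Let $\I_k$ be the
family of all subintervals of $[0,1]$ with length in $[h/4,h]$ and endpoints in
$2^{-j}h\mathbb Z$. Here $N\le C4^j\le Ch^{-u_1/2}$, so Step 1 provides $\Err_k$
with $\E\Err_k\le Ch^{u_1/2}$. For $I$ of length in $(h/2,h]$, let
$I^\circ\in\I_k$ be the largest subinterval of $I$ with endpoints in this grid.

Take $\Phi=V$. Then $|V_I-V_{I^\circ}|$ is at most $d(\diam\gamma(I))^{d-1}$
times the sum of the diameters of $\gamma$ on the two pieces of
$I\setminus I^\circ$. Each $Q$ meets a bounded number of intervals of $\pi^k$.
By H\"older's inequality, for \emph{every} partition $\pi$,
\[
 \sum_{I\in\pi^k}|\Delta_I-\Delta_{I^\circ}|\le\Err_k':=
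 C\Big(\sum_QO_{Q,0}^d\Big)^{1-1/d}\Big(\sum_QO_{Q,j}^d\Big)^{1/d}
 +C\sum_Q\Theta^*_{Q,j}.
\]
By (\ref{maximal}), $\E\Err_k'\le C2^{-ju/d}$. Hence
$\sum_k(\Err_k+\Err_k')<\infty$ almost surely, and these variables do not depend
on the partition. Taking $x=2^{ku_1/2}$ in (\ref{onescale}) gives
\[
 \Prob\{S(\pi_n^k)>\Err_k+\Err_k'+C2^{-ku_1/2}\}\le C2^k\exp(-2^{ku_1/2}).
\]
With $K=4/u_1$, the right side is summable over the pairs $(n,k)$ with
$2^{-k-1}<(\log n)^{-K}$. The Borel--Cantelli lemma, (\ref{decomp}) and the
continuity of $\Theta$ complete the proof of Theorem \ref{th1}.

Finally let $\Phi=D^\nu$ with $\nu$ compactly supported. The same argument shows
that the sums of the $D^\nu_{I^\circ}$ converge almost surely and uniformly to
$c\,\Theta$. Let $t$ and $t^\circ$ be the left endpoints of $I$ and $I^\circ$.
Then $f_{t^\circ}=f_t\circ f^\omega_{t^\circ-t}$ with
$\omega=U_{t+\cdot}-U_t$, and $t^\circ-t\le2^{-j}h$. By L\'evy's modulus of
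continuity, $U$ oscillates by $O(\sqrt{k2^{-j}h})=o(\sqrt h)$ on $[t,t^\circ]$.
By the Loewner equation, $h^{-1/2}f^\omega_{t^\circ-t}(\sqrt h\,\cdot)$ therefore
tends to the identity locally uniformly as $k\to\infty$, uniformly in $I$. By
(\ref{koebe}), $D^\nu_I/D^\nu_{I^\circ}\to1$ uniformly in $I$. Since the summands
are nonnegative, this finishes the proof.
\end{proof}

\subsection{Outline of the paper}

Section \ref{rev} studies the weighted reverse flow. The martingale and the
diffusion used there are not new: they come from \cite{RS,Ldim} and are also
central in \cite{LS,JVL}. Lemma \ref{main} is proved in Section \ref{pf}. Our
bound on $\E V_I$ is of the kind found in \cite{FT}; the new step is the
comparison of conditional expectations in Proposition \ref{mix}. The summation
above follows the pattern of McLeish's mixingales \cite{McLeish} and Freedman's
inequality \cite{Freedman}. Section \ref{eight} treats $\kappa=8$, where the
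diffusion is null recurrent.

\section{The weighted reverse flow}\label{rev}

\subsection{The martingale}

Let $B$ be a standard Brownian motion with filtration $\G_s$, and define
univalent maps $Z_s:\Half\to\Half$ by
\[
 dZ_s(z)=-\frac a{Z_s(z)}\,ds+dB_s,\qquad Z_0(z)=z .
\]
If $t$ is fixed and $B_s=U_t-U_{t-s}$, then $Z_s(z)=g_{t-s}(f_t(z))-U_{t-s}$.
Hence
\begin{equation}\label{split}
 f_t=f_{t-s}\circ Z_s,\qquad\text{with $\G_s$ independent of $\F_{t-s}$},
 \qquad0\le s\le t .
\end{equation}
When $z$ is fixed we also write $Z_s=X_s+iY_s$ for the point $Z_s(z)$. We have
\[
 \partial_s\log Y_s=\frac a{|Z_s|^2},\qquad
 \partial_s\log|Z_s'(z)|=a\frac{X_s^2-Y_s^2}{|Z_s|^4}.
\]
Thus $\delta_s:=y|Z_s'(z)|/Y_s$ decreases from $1$. Also
\begin{equation}\label{det}
 y\le Y_s\le\sqrt{y^2+2as},\qquad|X_s|\le|x|+2\max_{s'\le s}|B_{s'}|,
\end{equation}
the last bound because the drift of $X$ points toward zero. Using
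\[
 d\log|Z_s|=-\Big(a+\frac12\Big)\frac{X_s^2-Y_s^2}{|Z_s|^4}\,ds
 +\frac{X_s}{|Z_s|^2}\,dB_s
\]
and the identities $d=1+r/(4a)$ and $(1-r)(4a-r)=0$, one checks that
\begin{equation}\label{mart}
 N_s(z)=|Z_s'(z)|^d\,H(Z_s(z))\qquad\text{satisfies}\qquad
 dN_s=\frac{rX_s}{|Z_s|^2}\,N_s\,dB_s .
\end{equation}
Since $|X_s|/|Z_s|^2\le1/y$, this is a true martingale. Let $\Prob^*_z$ be the
measure weighted by $N_s(z)/H(z)$. We omit the subscript when $z=i$. By
Girsanov's theorem,
\[
 dX_s=(r-a)\frac{X_s}{|Z_s|^2}\,ds+dW_s
\]
for a $\Prob_z^*$-Brownian motion $W$. Define
\[
 m(t,z)=\E|f_t'(z)|^d=H(z)\,\E_z^*[1/H(Z_t)],\qquad m(t)=m(t,i).
\]
Scaling gives $m(b^2t,bz)=m(t,z)$. For the flow started at $i$ and $0\le s\le t$,
let
\[
 \varrho_{t,s}=\E^*\Big[\frac1{m(t)H(Z_t)}\Bigm|\G_s\Big]
 =\frac{m(t-s,Z_s)}{m(t)\,H(Z_s)} .
\]
In the coupling (\ref{split}),
\begin{equation}\label{tilt}
 \E[|f_t'(i)|^d;E]=m(t)\,\E^*[\varrho_{t,s};E],\qquad E\in\G_s .
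\end{equation}

\subsection{The corresponding SDE}

Introduce the clock $l=\int_0^s|Z_{s'}|^{-2}ds'$, with inverse $s=\sigma(l)$, and
define $J_l$ by $\sinh J_l=X_{\sigma(l)}/Y_{\sigma(l)}$. Under $\Prob^*_z$,
It\^o's formula gives
\begin{equation}\label{J}
 dJ_l=-q\tanh J_l\,dl+d\tilde W_l
\end{equation}
for a Brownian motion $\tilde W$. Moreover,
\[
 Y_{\sigma(l)}=ye^{al},\qquad
 \sigma(l)=\int_0^ly^2e^{2al'}\cosh^2J_{l'}\,dl',\qquad
 \delta_{\sigma(l)}=\exp\Big\{-2a\int_0^l\sech^2J_{l'}\,dl'\Big\}.
\]
So $J$ on $[0,l]$ determines $B$ on $[0,\sigma(l)]$, and with it the map
$Z_{\sigma(l)}$. Since $J$ is recurrent, $\delta_s\to0$ almost surely under
$\Prob_z^*$. The generator $\mathcal L$ of (\ref{J}) satisfies
\begin{equation}\label{lyap}
 \mathcal L\cosh^\beta=\big[-c_\beta+(c_\beta+\beta/2)\sech^2\big]\cosh^\beta,
 \qquad c_\beta=\beta(q-\beta/2).
\end{equation}

\begin{lemma}\label{moments}
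Let $\kappa\ne8$, and fix $\beta$ with $2\alpha<\beta<\min\{2q,2\}$.
\begin{itemize}
\item[(i)] $\E_z^*[\sigma(l)^{\beta/2}]\le C(|z|e^{al})^\beta$, and
$\Prob_z^*\{Y_t\le v\}\le C\big(v|z|/(y\sqrt t)\big)^\beta$.
\item[(ii)] $\E^*\delta_{\sigma(l)}\le e^{-ul}$, and $\E^*\delta_s\le Cs^{-u}$.
\item[(iii)] $m(t,z)\le CH^+(z)(1+t)^{-\alpha}$. For $t\ge1$ we have
$m(t)\ge ct^{-\alpha}$, and $\E^*[\varrho_{t,s}^{\,p}]\le C$ for some $p>1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By (\ref{lyap}), $\mathcal L\cosh^\beta\le-c_\beta\cosh^\beta+C$ with
$c_\beta>0$. Hence $\E_z^*\cosh^\beta J_l\le C\cosh^\beta J_0$. The drift in
(\ref{J}) is bounded, so the same bound holds for the mean of the supremum over
$[l,l+1]$. Now cut the integral for $\sigma(l)$ into unit pieces, and use the
subadditivity of $x^{\beta/2}$ and $y\cosh J_0=|z|$. This gives the first bound.
The second follows because $\{Y_t\le ye^{al}\}=\{\sigma(l)\ge t\}$.

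(ii) Choose $\beta'\in(0,2q)$ so small that $c_{\beta'}+\beta'/2\le2a$. By
(\ref{lyap}), $e^{c_{\beta'}l}\delta_{\sigma(l)}\cosh^{\beta'}J_l$ is a
supermartingale. This gives the first bound. For the second, use
$\E^*\delta_s\le\E^*\delta_{\sigma(l)}+\Prob^*\{\sigma(l)>s\}$ with $l$ a small
multiple of $\log s$.

(iii) Take $p>1$ with $2\alpha p<\beta$. Since $1/H(Z_t)\le Y_t^{-2\alpha}$ and
$Y_t\ge y$, part (i) shows that the $L^p(\Prob^*_z)$ norm of $1/H(Z_t)$ is at
most $y^{-2\alpha}\min\{1,C|z|^{2\alpha}t^{-\alpha}\}$. This gives the upper
bound on $m(t,z)$. For $z=i$ and $t\geq1$, we have $\E^*X_t^2\le(1+2r)t$.
Together with (i) and (\ref{det}), this shows that
$c\sqrt t\le Y_t\le|Z_t|\le C\sqrt t$ with probability at least $1/2$. Hence
$m(t)\ge ct^{-\alpha}$. The bound on $\varrho_{t,s}$ now follows from Jensen's
inequality.
\end{proof}

\begin{lemma}\label{coupling}
For every $\kappa$ there is a function $\eta:[1,\infty)\to(0,1]$ tending to zero,
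with $\eta(s)\le Cs^{-u}$ if $\kappa\ne8$, such that the following holds. For
each $s\ge1$ there are $l\ge0$ and a coupling of two flows $Z,\tilde Z$ of law
$\Prob^*$, in which $\tilde Z$ is independent of $J$ on $[0,l]$, such that with
probability at least $1-\eta(s)$,
\begin{equation}\label{good}
 \sigma(l)\le s,\qquad\delta_{\sigma(l)}\le\eta(s),\qquad
 \rho(Z_s(i),\tilde Z_s(i))\le\eta(s).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $s$ is large. Suppose that $J=\tilde J$ on $[l',\infty)$ and
that $\tilde\sigma(l')\le s$. Then
\begin{equation}\label{shift}
 \tilde Z_s(i)=Z_{s'}(i),\qquad s'=s+\sigma(l')-\tilde\sigma(l').
\end{equation}
Note also that the drift of $Z(i)$ under $\Prob^*$ is at most $C/Y$ in absolute
value.

Let $\kappa\ne8$. By (\ref{lyap}) and the drift criterion for exponential
ergodicity \cite[Theorem 6.1]{MT}, the law of $J_l$ is within
$C\cosh^\beta(J_0)e^{-ul}$ of the invariant law in total variation. Take
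$l=(\log s)/(32a)$. Run $J$ and $\tilde J$ independently up to time $l$. Then
couple them so that they agree on $[2l,\infty)$ with probability at least
$1-Ce^{-ul}$. Given $J$ on $[0,l]$, the law of $\tilde J$ is its unconditional
law. By Lemma \ref{moments} and the Gaussian tail bound, off an event of
probability $Cs^{-u}$ we have $\delta_{\sigma(l)}\le s^{-u}$ and
\[
 \sigma(2l),\ \tilde\sigma(2l)\le s^{1/4},\qquad Y_{s/2}\ge s^{1/4},\qquad
 \max_{|s'-s|\le s^{1/4}}|W_{s'}-W_s|\le s^{3/16}.
\]
By (\ref{shift}), the hyperbolic distance in (\ref{good}) is then at most
$Cs^{-1/16}$.

Let $\kappa=8$, so that $J$ is a Brownian motion. Given $\eta>0$, choose $l$ with
$\Prob^*\{\delta_{\sigma(l)}>\eta\}<\eta/2$. Run the copies independently until
they first meet after time $l$, and together afterwards. The shift $s'-s$ in
(\ref{shift}) is a finite random variable that does not depend on $s$. Since $W$
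has stationary increments and $Y_s\to\infty$, the distance in (\ref{good}) tends
to zero in probability as $s\to\infty$.
\end{proof}

\subsection{A change of variables}

We now use the forward flow $\hat Z_t=\hat X_t+i\hat Y_t=g_t(w)-U_t$. For
$\Im w>\eps$, let $\tau_\eps=\tau_\eps(w)$ be the time at which $\hat Y_t=\eps$.
The map $(s,x)\mapsto g_s^{-1}(x+i\eps)$ is a $C^1$ bijection from
$(0,\infty)\times\R$ onto the set of such $w$ with $\tau_\eps<\infty$. By the
Loewner equation, its Jacobian is $|f_s'(z)|^2a\eps/|z|^2$ with $z=x-U_s+i\eps$.
Hence, for any measurable $k\ge0$,
\begin{equation}\label{coarea}
 \int_{\tau_\eps(w)\le t}k(w,\hat Z_{\tau_\eps})\,M_{\tau_\eps}(w)\,dA(w)
 =\int_0^t\!\int_\R k(f_s(z),z)\,|f_s'(z)|^dG(z)\frac{a\eps}{|z|^2}\,dx\,ds,
\end{equation}
where $z=x+i\eps$ on the right.

\begin{lemma}\label{flux}
If $\kappa\ne8$, then $\phi G\,dA$ is tame and $\int_\Half H\phi G\,dA=c_0$.
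\end{lemma}

\begin{proof}
Let $\hat\Prob_w$ be the measure weighted by $M(w)$, which is a true martingale
up to each time $\tau_\eps\wedge t$. This is two-sided radial $SLE_\kappa$ if
$\kappa<8$, and it is $\Prob$ otherwise. By definition,
$\phi(w)=\hat\Prob_w\{T_w\le1\}$. Under $\hat\Prob_w$, the process $\hat Z$ is a
real Brownian motion plus a drift bounded by $C/|\hat Z|$. Therefore
\begin{equation}\label{gauss}
 \hat\Prob_w\{|\hat Z_s|\le|w|/2\text{ for some }s\le1\}\le Ce^{-c|w|^2},
\end{equation}
and $\hat Z_s\to0$ as $s\uparrow T_w$ on $\{T_w<\infty\}$. In particular,
$\phi(w)\le Ce^{-c|w|^2}$. Tameness follows, because $\alpha<q$ and
\[
 H^+G=(1+|z|)^{2\alpha}|z|^{-2\alpha}(\sin\theta)^{2q-2\alpha-1},\qquad
 e^{\rho(z,i)}\le(1+|z|^2)/y .
\]
Now take $t=1$ and $k(w,z)=H(w)1\{|\Re z|\le1\}$ in (\ref{coarea}), and take
expectations. By (\ref{mart}), $\E[|f_s'(z)|^dH(f_s(z))]=H(z)$. So
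\[
 \int_{\Im w>\eps}HG(w)\,\hat\Prob_w\{\tau_\eps\le1,\ |\hat X_{\tau_\eps}|\le1\}
 \,dA(w)=\int_{-1}^1HG(x+i\eps)\frac{a\eps\,dx}{x^2+\eps^2}.
\]
As $\eps\to0$, the right side tends to $c_0$. The left side tends to
$\int H\phi G\,dA$ by (\ref{gauss}) and dominated convergence.
\end{proof}

\section{Proof of Lemma \ref{main}}\label{pf}

\subsection{Regular functionals}

By a \emph{functional} we mean a measurable function $\Phi(f,\omega)\ge0$ of a
univalent map $f$ on $\Half$ and a path $\omega\in C[0,1]$, such that
$\Phi(bf,\omega)=b^d\Phi(f,\omega)$ for $b>0$. For $I=[t,t+h]$ we put
\[
 \Phi_I=\Phi\big(f_t(\sqrt h\,\cdot),\omega_I\big),\qquad
 \omega_I(s)=h^{-1/2}(U_{t+hs}-U_t).
\]
By scaling it suffices to study $h=1$, and \emph{in this section $I=[t,t+1]$}.

\begin{definition}
A functional is \emph{$L$-regular} if $\Phi(f,\omega)\le L|f'(i)|^d$ and, for all
$\omega$ and all univalent $g:\Half\to\Half$ and $F:\Half\to\mathbb C$,
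\[
 \left|\frac{\Phi(F\circ g,\omega)}{|(F\circ g)'(i)|^d}
 -\frac{\Phi(g,\omega)}{|g'(i)|^d}\right|\le L\,\frac{|g'(i)|}{\Im g(i)}.
\]
\end{definition}

Let $K_N$ be the closed hyperbolic ball of radius $\log N$ about $i$, where
$N\ge2$. If $z,z'\in K_N$, then
\begin{equation}\label{blocks}
 |f'(z)|^d\quad\text{and}\quad|f(z)-f(z')|^d\quad\text{are $N^C$-regular}.
\end{equation}
Indeed, the first condition is (\ref{koebe}). For the second, let
$\delta=|g'(i)|/\Im g(i)$. By (\ref{koebe}), $g(K_N)$ lies in the disk of radius
$N^C\delta\,\Im g(i)$ about $g(i)$. If $N^C\delta\le1/2$, then
$F'=F'(g(i))(1+O(N^C\delta))$ on this disk, which suffices. Otherwise the second
condition follows from the first, with a larger exponent $C$.

Let $\Phi$ be $L$-regular, and put
\[
 \Phi^\#(f)=\frac{\E\,\Phi(f,U)}{|f'(i)|^d}\in[0,L],\qquad
 R_l=\Phi^\#(Z_{\sigma(l)}).
\]
For $s\ge\sigma(l)$, the map $Z_s$ is $Z_{\sigma(l)}$ followed by a univalent
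map. Hence, for every univalent $F$,
\begin{equation}\label{memory}
 |\Phi^\#(F\circ Z_s)-R_l|\le L\,\delta_{\sigma(l)},\qquad s\ge\sigma(l).
\end{equation}
In particular, $R_l$ converges $\Prob^*$-almost surely to a limit $R_\infty$. We
define
\[
 c(\Phi)=\E^*R_\infty .
\]

Let $\bar\eta(t,s)$ be the sum of $\eta(s)$ and the supremum of
$\E^*[\varrho_{t,s};E]$ over events $E$ of probability at most $\eta(s)$, on any
extension of the probability space. By H\"older's inequality and Lemma
\ref{moments}(iii),
\begin{equation}\label{etabar}
 \bar\eta(t,s)\le Cs^{-u}\qquad(\kappa\ne8).
\end{equation}

\begin{proposition}\label{mix}
For every $\kappa$, if $\Phi$ is $L$-regular and $1\le s\le t$, then
\[
 \E\,\big|\E[\Phi_I-c(\Phi)D_I\mid\F_{t-s}]\big|\le CL\,m(t)\,\bar\eta(t,s).
\]
\end{proposition}

\begin{proof}
Fix $F=f_{t-s}$ and let $\psi=|F'|^d/H$. By (\ref{split}), and since $\omega_I$
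is independent of $\F_t$,
\[
 \E[\Phi_I\mid\F_{t-s}]=\E^*\big[\psi(Z_s(i))\,\Phi^\#(F\circ Z_s)\big],\qquad
 \E[D_I\mid\F_{t-s}]=\E^*\big[\psi(Z_s(i))\big].
\]
Use the coupling of Lemma \ref{coupling}, whose expectation we also denote by
$\E^*$. Let $E$ be the event that (\ref{good}) fails. By independence,
\[
 \E^*[R_l]\;\E^*[\psi(Z_s(i))]=\E^*[R_l\,\psi(\tilde Z_s(i))],
\]
and by (\ref{memory}), $|c(\Phi)-\E^*R_l|\le2L\eta(s)$. Off $E$, we have
$|\Phi^\#(F\circ Z_s)-R_l|\le L\eta(s)$ by (\ref{memory}), and
$|\psi(\tilde Z_s(i))/\psi(Z_s(i))-1|\le C\eta(s)$ by (\ref{koebe}). Therefore
\[
 \big|\E[\Phi_I-c(\Phi)D_I\mid\F_{t-s}]\big|\le CL\eta(s)\,\E^*[\psi(Z_s(i))]
 +L\,\E^*\big[\psi(Z_s(i))+\psi(\tilde Z_s(i));E\big].
\]
The coupling does not depend on $F$, so we may average over $F$ first. This
replaces $\psi(z)$ by $m(t-s,z)/H(z)$. Thus $\psi(Z_s(i))$ becomes
$m(t)\varrho_{t,s}$, and similarly for the second copy.
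\end{proof}

\subsection{Approximation by regular functionals}

If $\kappa\ne8$, let $\lambda(t)=(1+t)^{-\alpha}$ and $H^\sharp=H^+$. If
$\kappa=8$, let $\lambda(t)=[\log(2+t)]^{-1/2}$ and
$H^\sharp(z)=e^{C\rho(z,i)}$, with $C$ large. In both cases,
\begin{equation}\label{inputs}
 m(t,z)\le CH^\sharp(z)\lambda(t),\qquad
 \liminf_{t\to\infty}\frac{m(t)}{\lambda(t)}>0,\qquad
 \lim_{s\to\infty}\limsup_{t\to\infty}\bar\eta(t,s)=0 .
\end{equation}
For $\kappa\ne8$ this is Lemma \ref{moments} and (\ref{etabar}). For $\kappa=8$
it follows from (\ref{koebe}) and Lemma \ref{crit} below, whose proof does not
use the present section.

We call $\Phi$ \emph{linear} if $\Phi(f,\omega)=\int|f'|^d\,d\nu_\omega$, where
the measures $\nu_\omega$ satisfy, for some $\eps>0$,
\begin{equation}\label{linear}
 \E\int H^\sharp(z)e^{\eps\rho(z,i)}\,\nu_U(dz)<\infty,\qquad
 \E[\nu_U(K_N)^2]\le CN^C .
\end{equation}
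If $\kappa\neq8$, then $D^\nu$ is linear for tame $\nu$. So is $\Theta$, with
$\nu_U=\mu_1$, by Theorem \ref{thB} and Lemma \ref{flux}.

\begin{lemma}\label{approx}
Let $\Phi$ be $V$ or a linear functional. Then $\E\Phi_I\le C\lambda(t)$. For
each $N\ge2$ there is a $CN^C$-regular functional $\Phi^N$ with
\[
 \E|\Phi_I-\Phi^N_I|\le CN^{-u}\lambda(t),\qquad t\ge0 .
\]
The limit $c(\Phi)=\lim_{t\to\infty}\E\Phi_I/m(t)$ exists, and
$|c(\Phi)-c(\Phi^N)|\le CN^{-u}$. We have $c(V)>0$, and
$c(\Phi)=\E\int H\,d\nu_U$ if $\Phi$ is linear.
\end{lemma}

\begin{proof}
Write $\|\omega\|$ for the supremum norm. For $\Phi=V$, take
\[
 V^N(f,\omega)=|f(f_1^\omega(i/N))-f(i/N)|^d\,1\{\|\omega\|\le N\}.
\]
By (\ref{det}), the points $i/N$ and $f_1^\omega(i/N)$ are within hyperbolic
distance $C\log(N+\|\omega\|)$ of $i$. So $V^N$ is $CN^C$-regular by
(\ref{blocks}). By (\ref{koebe}) we also have
\begin{equation}\label{crude}
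 |f_{t+1}(i/N)-f_t(i/N)|\le(N+\|\omega_I\|)^C\,|f_t'(i)|,
\end{equation}
and the two factors are independent. Since $\lambda$ is decreasing, Minkowski's
inequality gives
\[
 \|\gamma(t)-f_t(i/N)\|_{L^d}\le\int_0^{1/N}m(t/y^2)^{1/d}\,dy
 \le C\lambda(t)^{1/d}/N,
\]
and the same bound holds with $t+1$ on the left. Taking $N=2$ shows that
$\E V_I\le C\lambda(t)$. For general $N$, (\ref{crude}) and the Gaussian tail of
$\|\omega_I\|$ give
$\|V_I^{1/d}-(V_I^N)^{1/d}\|_{L^d}\le C\lambda(t)^{1/d}/N$. H\"older's inequality
then gives $\E|V_I-V_I^N|\le C\lambda(t)/N$.

For linear $\Phi$, the bound on $\E\Phi_I$ follows from (\ref{inputs}). Take
\[
 \Phi^N(f,\omega)=1\{\nu_\omega(K_N)\le N^p\}\int_{K_N}|f'|^d\,d\nu_\omega .
\]
This is $CN^{C+p}$-regular by (\ref{blocks}). By independence, (\ref{inputs}) and
(\ref{linear}), the error is at most $C\lambda(t)(N^{-\eps}+N^{C-p})$. We fix $p$
large.

By Proposition \ref{mix} and (\ref{inputs}), $\E\Phi^N_I/m(t)\to c(\Phi^N)$ as
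$t\to\infty$. The lower bound on $m(t)$ now shows that $c(\Phi)$ exists and that
$|c(\Phi)-c(\Phi^N)|\le CN^{-u}$.

Let $\tilde\gamma$ be the tip at time $1$ of the curve driven by $\omega_I$. It
is independent of $f_t$. With positive probability it lies in a fixed compact
subset of $\Half$, since otherwise scaling would confine the whole curve to $\R$.
As $\gamma(t)\notin f_t(\Half)$, the Koebe $1/4$-theorem shows that on this event
\[
 |\gamma(t+1)-\gamma(t)|\ge\tfrac14\Im(\tilde\gamma)\,|f_t'(\tilde\gamma)|
 \ge c|f_t'(i)| .
\]
Hence $c(V)>0$.

It remains to find the constant of the functional $|f'(z)|^d$. By (\ref{mart}),
\[
 \E^*\left[\frac{|Z_s'(z)|^d}{|Z_s'(i)|^d}\cdot\frac{H(Z_s(z))}{H(Z_s(i))}\right]
 =\E N_s(z)=H(z).
\]
The first ratio is bounded and tends to $R_\infty$. The second is bounded by the
Schwarz lemma. It tends to $1$, because
$|Z_s(z)-Z_s(i)|\le C_z\delta_s\Im Z_s(i)$ by (\ref{koebe}). So the constant is
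$H(z)$. By Fubini's theorem,
\[
 c(\Phi^N)=\E\Big[\int_{K_N}H\,d\nu_U;\ \nu_U(K_N)\le N^p\Big],
\]
and this tends to $\E\int H\,d\nu_U$.
\end{proof}

\subsection{Remainder of proof}

Let $\kappa\ne8$. Since $d/2+\alpha=1$, scaling reduces Lemma \ref{main} to
$h=1$. Part (a) and the values of the constants are contained in Lemmas
\ref{moments}, \ref{flux} and \ref{approx}. By Proposition \ref{mix},
(\ref{etabar}) and Lemma \ref{approx}, the left side of (b) is at most
$Ct^{-\alpha}(N^Cs^{-u}+N^{-u})$. Taking $N=2s^\eps$ with $\eps$ small proves
(b).

For (c), we may assume by (a) that $\Lambda$ is large. Let $F=f_{t-s}$,
$I'=[t-s,t-s+\Lambda]$ and $\rho_s=\rho(Z_s(i),i\sqrt\Lambda)$. By (\ref{split})
and (\ref{koebe}),
\[
 |f_t'(i)|=\delta_sY_s\,|F'(Z_s(i))|\le\delta_se^{C\rho_s}\sqrt\Lambda\,
 |F'(i\sqrt\Lambda)| .
\]
That is, $D_I\le(\delta_se^{C\rho_s})^dD_{I'}$. We have
$e^{\rho_s}\le(\Lambda+|Z_s|^2)/(\sqrt\Lambda\,Y_s)$ and
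$\E^*|Z_s|^2\le C\Lambda$. So Lemma \ref{moments}(i) gives
$\Prob^*\{e^{\rho_s}>x\}\le Cx^{-u}$, uniformly in $\Lambda$. Combining this with
Lemma \ref{moments}(ii), we find $u_0>0$ and an event $E\in\G_s$ with
$\Prob^*(E)\le C\Lambda^{-u}$, off which $D_I\le\Lambda^{-u_0}D_{I'}$. By
(\ref{tilt}), H\"older's inequality and Lemma \ref{moments}(iii),
\[
 \E(D_I-\Lambda^{-u_0}D_{I'})^+\le\E[D_I;E]\le Ct^{-\alpha}\Lambda^{-u}.
\]
Finally, $\Phi_I\le CN^CD_I+|\Phi_I-\Phi_I^N|$. Taking $N=\Lambda^\eps$ with
$\eps$ small proves (c). \qed

\section{The case $\kappa=8$}\label{eight}

In this section $a=1/4$, $d=2$, $G\equiv1$ and $H(z)=|z|/y$. Constants may depend
on the parameters $t,b,\beta$ below, and on compact sets.

\subsection{The forward flow}

Run the forward flow from $w=x+iy$ with the clock $l=\int|\hat Z|^{-2}dt$, and
put $\sinh\hat J=\hat X/\hat Y$. It\^o's formula shows that $\hat J$ is a
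standard Brownian motion in this clock, and that
\[
 \hat Y=ye^{-l/4},\qquad
 \Upsilon:=\frac{\hat Y}{|g'(w)|}
 =y\exp\Big\{-\frac12\int_0^l\sech^2\hat J\Big\}.
\]
We use a standard consequence of Brownian scaling. As $\ell\to\infty$, a Brownian
motion $J$ with a fixed starting point satisfies the following with probability
tending to one.
\begin{equation}\label{bm}
\begin{gathered}
 \text{$J$ has a zero in $[\ell^{1/2},\ell^{3/4}]$},\qquad
 \max_{[0,\ell^{3/4}]}|J|\le\ell^{1/2},\qquad
 \int_0^{\ell^{1/2}}\sech^2J\ge\ell^{1/5}.
\end{gathered}
\end{equation}

For $b>0$, let $A_{\eps,b}(t)$ be the area of the set of $w$ such that
$\tau_\eps(w)\le t$ and $|\hat J|\le b$ at time $\tau_\eps$. By (\ref{coarea}),
with $z_j=\sinh j+i$,
\begin{equation}\label{area}
 A_{\eps,b}(t)=\frac14\int_0^t\!\int_{-b}^b|f_s'(\eps z_j)|^2\,
 \frac{dj}{\cosh j}\,ds .
\end{equation}

\begin{proposition}\label{lln}
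Let $\ell=4\log(1/\eps)$. For fixed $b,t>0$, as $\eps\to0$,
\[
 \frac{\sqrt{2\pi\ell}}{2b}\,A_{\eps,b}(t)\longrightarrow\Theta_t\qquad
 \text{in }L^1 .
\]
\end{proposition}

\begin{proof}
Let $\xi(w)$ be $\sqrt{2\pi\ell}/(2b)$ times the indicator that $|\hat J|\le b$
at time $\tau_\eps$. At that time the clock reads $\ell+4\log y$. Hence
$\E\xi(w)\to1$, and $\E\xi(w)\le C$ if $y\ge\sqrt\eps$.

Suppose that $|w|$ is large, $\xi(w)>0$ and $\tau_\eps\le t$. Then $|\hat Z|$
reaches $|w|/2$ before time $t$, and at that moment $\hat Y\ge cy$. By
(\ref{gauss}), scaling and the Markov property, $\E[\xi(w);\tau_\eps\le t]$ is at
most $Ce^{-c|w|^2}$ if $y\ge\sqrt\eps$, and at most $C\sqrt\ell\,e^{-c|w|^2}$
otherwise. It therefore suffices to show that, for each compact rectangle
$\mathcal R\subset\Half$,
\begin{equation}\label{goal}
 \int_{\mathcal R}\big(\xi(w)1\{\tau_\eps\le t\}-1\{T_w\le t\}\big)\,dA(w)
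 \longrightarrow0\qquad\text{in }L^1 .
\end{equation}

Fix $\beta\in(0,1/2)$ and $w\in\mathcal R$. Let $\tau'=\tau_{\eps^\beta}(w)$ and
$\xi_s=\E[\xi(w)\mid\F_s]$. The clock advances by $(1-\beta)\ell$ between $\tau'$
and $\tau_\eps$, so $\xi_{\tau'}\le(1-\beta)^{-1/2}$. Since
$\E\xi_{\tau'}\to1$, we get
\begin{equation}\label{early}
 \limsup_{\eps\to0}\E|\xi_{\tau'}-1|\le2\big[(1-\beta)^{-1/2}-1\big].
\end{equation}

Let $\mathbb D_v=\{z\in\Half:|z|<v\}$. Off an event of probability $O(\eps^u)$,
we have $|\hat J|\le(\beta/4)\log(1/\eps)$ up to time $\tau_\eps$. This implies
\begin{equation}\label{short}
 \hat Z_{\tau'}\in\mathbb D_{\eps^{\beta/2}},\qquad
 \tau_\eps-\tau'\le2\eps^{3\beta/2}.
\end{equation}
Off another such event, the curve driven by $U_{\tau'+\cdot}-U_{\tau'}$ stays
within $\eps^{\beta/2}$ of the origin up to time $2\eps^{3\beta/2}$. Since
$\xi\le C\sqrt\ell$, these two exceptional events contribute $o(1)$ to all the
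expectations below.

Let $E_w\in\F_{\tau'}$ be the event that
$\hat Z_{\tau'}\in\mathbb D_{\eps^{\beta/2}}$ and
$\diam f_{\tau'}(\mathbb D_{\eps^{\beta/2}})\le1/\ell$. We claim that
\begin{equation}\label{claim}
 \Prob(E_w)\to1 .
\end{equation}
Let $S$ be the first time at which $\hat J=0$ after the clock reaches
$\sqrt\ell$. By (\ref{bm}), with probability tending to one,
$\hat Y_S\ge\eps^{\beta/4}$ and $\Upsilon_S\le\ell^{-2}$. On this event
$S<\tau'$, and
\[
 f_{\tau'}(z)=f_S\big(\hat Y_S\,\tilde f_{\tilde\tau}(z/\hat Y_S)\big).
\]
Here $\tilde f$ belongs to an $SLE_8$ curve $\tilde\gamma$ independent of $\F_S$.
Given $\F_S$, the time $\tilde\tau$ is a stopping time for $\tilde\gamma$, and it
precedes the time $\tilde T$ at which $\tilde\gamma$ swallows $i$. Let
$\mathcal U=\tilde f_{\tilde\tau}(\mathbb D_{\eps^{\beta/4}})$. By (\ref{short}),
$i\in\mathcal U$ with probability tending to one.

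Choose $C_1$ so that $SLE_8$ covers $\mathbb D_1$ by time $C_1$ with probability
at least $1/2$. Given the past at time $\tilde\tau$, we have
$\mathcal U\subset\tilde\gamma[\tilde\tau,\tilde\tau+C_1\eps^{\beta/2}]$ with
probability at least $1/2$. Hence, on the event under consideration,
\[
 \Prob\{\diam\mathcal U>\tfrac12\mid\F_S\}\le
 2\,\Prob\Big\{\max_{s\le\tilde T}\diam\tilde\gamma[s,s+C_1\eps^{\beta/2}]
 >\tfrac12\Big\},
\]
and the right side tends to zero by continuity. If $\mathcal U$ is within $1/2$
of $i$, then (\ref{koebe}) gives
$\diam f_S(\hat Y_S\,\mathcal U)\le C\Upsilon_S\le1/\ell$ for small $\eps$. This
proves (\ref{claim}).

Let $\tau''$ be the minimum of $\tau_\eps$ and the first time after $\tau'$ at
which $|\gamma-w|\ge2/\ell$. Put
\[
 \zeta(w)=1_{E_w}1\{\tau'\le t\}\,(\xi_{\tau''}-\xi_{\tau'}).
\]
This is a stochastic integral over a time interval during which $\gamma$ is
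within $2/\ell$ of $w$. Hence $\E[\zeta(w)\zeta(w')]=0$ if $|w-w'|>4/\ell$. Since
$|\zeta|\le C\sqrt\ell$,
\begin{equation}\label{orth}
 \E\Big(\int_{\mathcal R}\zeta\,dA\Big)^2\le C\ell\cdot\ell^{-2}\longrightarrow0 .
\end{equation}

On $E_w$, and off the exceptional events, $\tau''=\tau_\eps$ and so
$\xi_{\tau''}=\xi$. Also $\E[\xi;E_w^c]\le C\,\Prob(E_w^c)\to0$. Since
$\tau'\to T_w$, (\ref{short}) gives
\[
 \E[\xi;\tau'\le t<\tau_\eps]\le C\,\Prob\{t-2\eps^{3\beta/2}\le\tau'\le t\}+o(1)
 \le C\,\Prob\{T_w=t\}+o(1).
\]
The event $T_w=t$ forces $\gamma(t)=w$, so it has probability zero for all but
countably many $w$. For all other $w$, these facts and (\ref{early}) give
\[
 \limsup_{\eps\to0}\E\big|\xi1\{\tau_\eps\le t\}-\zeta-1\{T_w\le t\}\big|
 \le2\big[(1-\beta)^{-1/2}-1\big].
\]
The expectation is bounded uniformly on $\mathcal R$. Integrating over $w$, using
(\ref{orth}), and letting $\beta\to0$ proves (\ref{goal}).
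\end{proof}

\subsection{The reverse flow}

\begin{lemma}\label{crit}
As $t\to\infty$:
\begin{itemize}
\item[(i)] $m(t)\sqrt{\log t}$ has a limit in $(0,\infty)$;
\item[(ii)] for each fixed $s$, $\varrho_{t,s}\to1$ in $L^1(\Prob^*)$;
\item[(iii)] $\E\big[|f_t'(i)|^2;\ |f_t'(i)|^2>t(\log t)^{-4}\big]=o(m(t))$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $b<1$. By scaling and (\ref{koebe}), $m(s,\eps z_j)=(1+O(b))\,m(\eps^{-2})$
for $1\le s\le1+b$ and $|j|\le b$, with an absolute implied constant. By
(\ref{area}),
\[
 \E[A_{\eps,b}(1+b)-A_{\eps,b}(1)]=\tfrac12b^2(1+O(b))\,m(\eps^{-2}).
\]
By Proposition \ref{lln} and $\E\Theta_t=t\,\E\Theta_1$, the left side is
asymptotic to $2b^2\,\E\Theta_1/\sqrt{2\pi\ell}$. Letting $\eps\to0$ and then
$b\to0$ gives (i).

Now consider the reverse flow from $i$ under $\Prob^*$, where $J$ is a Brownian
motion. Let $S$ be the first time at which $J=0$ after the clock reaches
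$\sqrt{\log t}$. By (\ref{bm}), there is an event in $\G_{S\wedge t}$, with
probability tending to one, on which
\[
 S\le\sqrt t,\qquad\log Y_S\le(\log t)^{3/4},\qquad\delta_S\le(\log t)^{-2}.
\]
On this event, $\varrho_{t,S}=m((t-S)/Y_S^2)/m(t)$, which tends to $1$ uniformly
by (i). Since $\varrho_{t,S\wedge t}$ is nonnegative with mean one, it tends to
$1$ in $L^1(\Prob^*)$. We have $S\ge\sqrt{\log t}$ because $|Z|\ge1$, so (ii)
follows by conditioning on $\G_s$. On the same event,
\[
 |Z_t'(i)|^2=\delta_t^2Y_t^2\le(1+t/2)(\log t)^{-4}.
\]
So (iii) follows from (\ref{tilt}), applied at the stopping time $S\wedge t$.
\end{proof}

Together with the bound $m(t)\le1+t/2$, this establishes (\ref{inputs}). Thus
Lemma \ref{approx} holds for $\kappa=8$.

\begin{proof}[Proof of Theorem \ref{th3}]
Fix $t\le1$. Let $I_k=[k/n,(k+1)/n]$ and
$\Delta_k=\Phi_{I_k}-c(\Phi)D_{I_k}$. We first show that, for a regular
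functional $\Phi$,
\begin{equation}\label{compare}
 \sqrt{\log n}\;\E\Big|\sum_{0\le k<\lfloor nt\rfloor}\Delta_k\Big|
 \longrightarrow0 .
\end{equation}
We have $\E|\Delta_k|\le Cm(k)/n$, so the terms with $k<\sqrt n$ are negligible.
For the other terms, $m(k)\le C/\sqrt{\log n}$. Let
$\bar\Delta_k=\Delta_k1\{D_{I_k}\le(\log k)^{-4}\}$. Since $k\le n$, scaling and
Lemma \ref{crit}(iii) give $\E|\Delta_k-\bar\Delta_k|=o(m(k)/n)$, uniformly in
these $k$.

Fix an integer $s$, and let
$\xi_k=\bar\Delta_k-\E[\bar\Delta_k\mid\F_{(k-s)/n}]$. Then $\xi_k$ and
$\xi_{k'}$ are orthogonal for $|k-k'|>s$, and
$\E\xi_k^2\le Cn^{-1}(\log n)^{-4}$. Hence
$\E(\sum\xi_k)^2\le Cs(\log n)^{-4}$. By Proposition \ref{mix}, the upper limit
of the left side of (\ref{compare}) is therefore at most
$C\limsup_{k\to\infty}\bar\eta(k,s)$. This tends to zero as $s\to\infty$, which
proves (\ref{compare}).

Since $n^{-1}\sum_{k<n}\lambda(k)\le C/\sqrt{\log n}$, Lemma \ref{approx} extends
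(\ref{compare}) to $V$ and to all linear functionals. One linear functional is
\[
 \Psi(f,\omega)=\frac14\int_0^1\!\int_{-1}^1|(f\circ f_s^\omega)'(z_j)|^2\,
 \frac{dj}{\cosh j}\,ds .
\]
Indeed, by (\ref{det}) its measure $\nu_\omega$ has bounded mass and lies within
hyperbolic distance $C\log(2+\|\omega\|)$ of $i$, so (\ref{linear}) holds. By
Lemma \ref{approx}, (\ref{mart}) and $H(z_j)=\cosh j$, we have $c(\Psi)=1/2$.

By (\ref{area}), $\Psi_{\pi_n}(t)=A_{\eps,1}(\lfloor nt\rfloor/n)$ with
$\eps=n^{-1/2}$. This differs from $A_{\eps,1}(t)$ by $O(1/n)$ in $L^1$. Since
$\ell=2\log n$, Proposition \ref{lln} gives
$\sqrt{\pi\log n}\,\Psi_{\pi_n}(t)\to\Theta_t$ in $L^1$. Applying (\ref{compare})
first to $\Psi$, and then to $\Phi=V$ or $\Phi=D^\nu$, we obtain
\[
 \sqrt{\log n}\;\Phi_{\pi_n}(t)\longrightarrow\frac{2c(\Phi)}{\sqrt\pi}\,\Theta_t
 \qquad\text{in }L^1 .
\]
The sums are increasing in $t$, and the limit is continuous and integrable. So
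the supremum over $t\le1$ of the difference also tends to zero in $L^1$. This
proves the theorem, with $c_8=2c(V)/\sqrt\pi$.
\end{proof}

\end{document}
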